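\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{propI}{Proposition I}
\newtheorem*{propII}{Proposition II}
\newtheorem*{thmA}{Theorem A}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\q}{\mathfrak q}
\begin{document}
\title[]{Construction of fields of degree $p$ with a prescribed unramified $p$-extension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Every finite group $G$ is the Galois group of an unramified extension of some number field $K$ (Fr\"ohlich \cite{Fr}). A well-known conjecture says that $K$ can always be taken to be a quadratic field; see \cite{KNS}, and \cite{Wo} for a quantitative form. It has been verified only for special families of groups, such as the cyclic and the alternating groups (\cite{Uc}, \cite{Ya}).

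The problem of making $K$ small is non-trivial already for $p$-groups. Nomura \cite{No} obtained an elementary abelian $p$-extension $K/\Q$, whose degree depends on $G$. For solvable $G$, Shafarevich's theorem and Abhyankar's lemma provide a cyclic field $K$ whose degree divides the exponent of $G$ (see Kim \cite{Kim} and \cite{KNS}). If $G$ is an \emph{abelian} $p$-group, then cyclic fields of degree $p$ suffice, by Smith's theorems \cite{Sm1}, \cite{Sm2} on the distribution of class groups; for odd $p$ see also Koymans and Pagano \cite{KP}. Some non-abelian $2$-groups, for example the quaternion group, have been realized over quadratic fields by explicit methods (\cite{Le}, \cite{Al}).

We shall prove that degree $p$ suffices for every finite $p$-group. Throughout, ``unramified'' includes the archimedean places.

\begin{thm}\label{thm1}
Let $G\ne1$ be a finite nilpotent group, $m$ the product of the prime numbers dividing $\#G$, and $F$ a number field. Then there are infinitely many cyclic extensions $K/F$ of degree $m$, split at the archimedean places, such that $K$ has an unramified Galois extension with group $G$.

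In particular, every finite $2$-group is the Galois group of an unramified extension of a real quadratic field.
\end{thm}

Thus the conjecture holds for all $2$-groups. We obtain nothing about groups of odd order over quadratic fields, and the quadratic fields of Theorem \ref{thm1} are never imaginary.

Theorem \ref{thm1} comes from a realization of nilpotent groups with prescribed inertia groups. The ramified primes can be found inside \emph{any} sufficiently large set of primes satisfying a congruence.

\begin{thm}\label{thm2}
Let $F$ be a number field and $T$ a finite set of primes of $F$. Let $W$ be a finite nilpotent group generated by $g_1,\dots,g_d$, and let $e$ be the least common multiple of the orders of the $g_j$. Then there is an integer $R$ with the following property.

For every set $S$ of $R$ primes $\q\notin T$ of $F$ with $N\q\equiv1\pmod e$, there are disjoint subsets $S_1,\dots,S_d$ of $S$, each with $\#W$ elements, and a Galois extension $L/F$ with group $W$ such that
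\begin{enumerate}
\item[(i)] $L/F$ is unramified outside $S_1\cup\dots\cup S_d$, and the primes in $T$ split completely in $L$;
\item[(ii)] for $\q\in S_j$, the inertia group and the decomposition group of some prime of $L$ above $\q$ are both equal to $\langle g_j\rangle$.
\end{enumerate}
\end{thm}

K\"onig, Neftin and Sonn \cite{KNS} asked whether a finite group $W$ always has a realization over $\Q$ in which all ramification indices divide the least $e$ such that $W$ is generated by elements of order dividing $e$. Theorem \ref{thm2} answers this affirmatively for nilpotent groups.

\section{Strategy of construction}
We write $G_F$ for the absolute Galois group of $F$. For every prime $\q$ of $F$ we fix a decomposition group in $G_F$, an arithmetic Frobenius element $\sigma_\q$ in it, and an element $\tau_\q$ of its inertia subgroup which topologically generates the tame quotient. Let $\Phi_{R,p}$ be the free pro-$p$ group on $x_1,\dots,x_R$. For a finite nilpotent group $W$ we put
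\[
\Phi_{R,W}=\prod_{p\mid\#W}\Phi_{R,p},
\]
and regard $x_i$ as an element of this product diagonally. A homomorphism $\Phi_{R,W}\to W$ is then given by an arbitrary choice of the images of the $x_i$. All homomorphisms are continuous.

The proof rests on two propositions. The first one is arithmetic. It says that, apart from one local relation for each ramified prime, only a bounded number of relations have to be satisfied.

\begin{propI}
Let $F$ be a number field, $T$ a finite set of primes of $F$, and $p$ a prime number. There is an integer $b$ with the following property. For any number $R$ of distinct primes $\q_1,\dots,\q_R\notin T$ with $N\q_i\equiv1\pmod p$, there are elements
\[
r_1,\dots,r_b,\ y_1,\dots,y_R\in\Phi_{R,p}
\]
such that, if $f:\Phi_{R,p}\to P$ is a homomorphism to a finite $p$-group with
\begin{equation}\label{rel}
f(r_k)=1\quad(1\le k\le b),\qquad
f(y_ix_iy_i^{-1})=f(x_i)^{N\q_i}\quad(1\le i\le R),
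\end{equation}
then there is a homomorphism $\varphi:G_F\to P$ which is unramified outside $\q_1,\dots,\q_R$, is trivial on the decomposition groups at $T$, and satisfies
\begin{equation}\label{values}
\varphi(\tau_{\q_i})=f(x_i),\qquad \varphi(\sigma_{\q_i})=f(y_i)\qquad(1\le i\le R).
\end{equation}
\end{propI}

We have no information about the elements $r_k$ and $y_i$. The second proposition shows that none is needed.

\begin{propII}
Let $W$ be a finite nilpotent group, let $g_1,\dots,g_d\in W$, and let $b\ge0$. There is an integer $R$ with the following property. For arbitrary elements $r_1,\dots,r_b,y_1,\dots,y_R$ of $\Phi_{R,W}$, there are disjoint subsets $B_1,\dots,B_d$ of $\{1,\dots,R\}$, each with $\#W$ elements, such that the homomorphism $f:\Phi_{R,W}\to W$ defined by
\begin{equation}\label{f}
f(x_i)=
\begin{cases}
g_j&(i\in B_j),\\
1&(i\notin B_1\cup\dots\cup B_d)
\end{cases}
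\end{equation}
satisfies $f(r_k)=1$ for all $k$, and $f(y_i)\in\langle g_j\rangle$ for all $j$ and all $i\in B_j$.
\end{propII}

We first deduce Theorem \ref{thm2}. Since the $g_j$ generate the nilpotent group $W$, every prime divisor $p$ of $\#W$ divides $e$. Choose $b$ so that Proposition I holds for all these $p$; this is possible because we may add relations $r_k=1$. Let $R$ be given by Proposition II, and let $S=\{\q_1,\dots,\q_R\}$ be as in the theorem. The elements provided by Proposition I for the various $p$ are the components of elements $r_k,y_i\in\Phi_{R,W}$. We apply Proposition II to them and obtain $B_1,\dots,B_d$ and $f$.

This $f$ satisfies \eqref{rel}. Indeed, if $f(x_i)=1$, both sides of the $i$-th local relation are $1$. If $i\in B_j$, both sides are $g_j$, because $f(y_i)$ commutes with $g_j$ and $N\q_i\equiv1\pmod e$. Applying Proposition I to each Sylow subgroup of $W$, we obtain $\varphi:G_F\to W$ which is unramified outside $S$, is trivial at $T$, and satisfies \eqref{values}. It is surjective, since its image contains every $g_j$. It is tame at $S$, since $N\q_i$ is prime to $\#W$. Hence, by \eqref{values}, the fixed field $L$ of $\ker\varphi$ and the sets $S_j=\{\q_i\mid i\in B_j\}$ have properties (i) and (ii).

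Next we deduce Theorem \ref{thm1}. Suppose first that $G$ is a $p$-group, generated by $a_1,\dots,a_s$. We work in the wreath product $G^p\rtimes\langle\gamma\rangle$, where $G^p$ is the product of $p$ copies of $G$, and $\gamma$ has order $p$ and moves the $i$-th factor to the $(i+1)$-st cyclically. Put
\[
g_0=\gamma,\qquad g_j=(a_j,1,\dots,1)\,\gamma\,(a_j,1,\dots,1)^{-1}\quad(1\le j\le s),
\]
and let $W=\langle g_0,\dots,g_s\rangle$ and $U=W\cap G^p$. Then $W$ is a $p$-group and $U$ is a normal subgroup of index $p$. Each $g_j$ has order $p$, and $\langle g_j\rangle\cap U=1$. Since
\[
g_jg_0^{-1}=(a_j,a_j^{-1},1,\dots,1),
\]
the first projection $U\to G$ is surjective.

Take $L/F$ as in Theorem \ref{thm2} for $W$ and $g_0,\dots,g_s$, and let $K$ be the fixed field of $U$. Then $K/F$ is cyclic of degree $p$ and split at the archimedean places. Every inertia group of $L/F$ meets $U$ trivially, so $L/K$ is unramified. The fixed field of $\ker(U\to G)$ is therefore an unramified Galois extension of $K$ with group $G$. The extension $K/F$ is ramified exactly at the primes in $S_0\cup\dots\cup S_s$. There are infinitely many primes $\q$ with $N\q\equiv1\pmod p$, so we may use infinitely many disjoint sets $S$, and these give distinct fields $K$.

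For nilpotent $G=\prod_pG_p$, choose in this way an unramified $G_p$-extension $M_p/K_p$ for each $p\mid\#G$. The compositum $K$ of the $K_p$ is cyclic of degree $m$ over $F$. As $[K:K_p]$ is prime to $p$, the extension $M_pK/K$ is unramified with group $G_p$. The compositum of the $M_pK$ is then unramified over $K$ with group $G$. This gives Theorem \ref{thm1}.

For $F=\Q$ and $p=2$ the argument shows more. For every finite $2$-group $G$ there are integers $n\le R$ such that, among any $R$ distinct odd primes, one can find $q_1,\dots,q_n$ for which $\Q(\sqrt{q_1\cdots q_n})$ has an unramified $G$-extension. By double counting, in every finite set of at least $R$ odd primes, a proportion at least $\binom Rn^{-1}$ of the $n$-element subsets has this property.

Proposition I is a consequence of the classical description of tame pro-$p$ Galois groups due to Shafarevich and Koch. For Proposition II we use Ramsey's theorem to pass to indices on which the Magnus coefficients of the $r_k$ and $y_i$ depend only on the relative order of the indices. When each $g_j$ is assigned to a block of $\#W$ such indices, every unwanted term is repeated a multiple of $p$ times.

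The Magnus coefficients of the $y_i$ are the arithmetic Milnor numbers of Morishita \cite{Mo}. The use of Ramsey's theorem to make a polynomial of bounded degree symmetric is known in complexity theory; see Alon and Beigel \cite{AB}. Arithmetic obstructions that one cannot compute are also removed by combinatorial means, of other kinds, in Shafarevich's shrinking procedure \cite[\S9.6]{NSW} and in \cite{Sm1}.

\section{Proof of Proposition I}
All cohomology groups in this section have coefficients in $\F_p$. Put
\[
a=\dim_{\F_p}(\Cl(F)\otimes\F_p),\qquad u=\dim_{\F_p}(\mathcal O_F^\times\otimes\F_p).
\]
We shall show that $b=2(a+u)+\#T$ has the required property.

Let $S=\{\q_1,\dots,\q_R\}$, and let $G_S$ be the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $S$. The maximal pro-$p$ quotient $D_i$ of the decomposition group at $\q_i$ has the pro-$p$ presentation
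\begin{equation}\label{local}
D_i=\langle\sigma_i,\tau_i\mid\sigma_i\tau_i\sigma_i^{-1}=\tau_i^{N\q_i}\rangle,
\end{equation}
where $\sigma_i,\tau_i$ are the images of $\sigma_{\q_i},\tau_{\q_i}$ (\cite[Chapter 10]{Ko}). We use the same letters for their images in $G_S$. We need the following theorem (\cite[Theorem 11.3]{Ko}).

\begin{thmA}
Let $V_S$ be the group of all $\alpha\in F^\times$ such that $(\alpha)$ is the $p$-th power of a fractional ideal and $\alpha\in F_\q^{\times p}$ for every $\q\in S$. Then the kernel of
\[
H^2(G_S)\longrightarrow\bigoplus_{i=1}^RH^2(D_i)
\]
embeds into the dual of $V_S/F^{\times p}$.
\end{thmA}

Since $V_S\subseteq V_\emptyset$, and $V_\emptyset/F^{\times p}$ is an extension of $\Cl(F)[p]$ by $\mathcal O_F^\times\otimes\F_p$, this kernel has dimension at most $a+u$.

By class field theory, $G_S^{\mathrm{ab}}$ is the $p$-part of the ray class group modulo $\q_1\cdots\q_R$. The subgroup generated by the $\tau_i$ is the $p$-part of the cokernel of
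\[
\mathcal O_F^\times\longrightarrow\prod_{i=1}^R(\mathcal O_F/\q_i)^\times,
\]
which has $p$-rank at least $R-u$. The quotient by this subgroup is the $p$-part of $\Cl(F)$. Hence
\begin{equation}\label{h1}
\dim_{\F_p}H^1(G_S)\ge R-u,
\end{equation}
and $G_S$ is generated by the $\tau_i$ and $a$ further elements.

Let $\Phi'$ be the free pro-$p$ group on $x_1,\dots,x_R,z_1,\dots,z_a$, and choose a surjection $\Phi'\to G_S$ sending $x_i$ to $\tau_i$. Let $y_i'\in\Phi'$ be a lift of $\sigma_i$, and let $\mathcal G$ be the quotient of $\Phi'$ by the relations
\[
y_i'x_iy_i'^{-1}=x_i^{N\q_i}\qquad(1\le i\le R).
\]
We obtain a surjection $\mathcal G\to G_S$. Its kernel $\mathcal N$ occurs in the exact sequence
\[
0\to H^1(G_S)\to H^1(\mathcal G)\to H^1(\mathcal N)^{\mathcal G}\to H^2(G_S)\to H^2(\mathcal G).
\]
By \eqref{local}, each homomorphism $D_i\to G_S$ factors through $\mathcal G$. Therefore the kernel of the last arrow is contained in the kernel in Theorem A. Together with \eqref{h1}, this yields
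\[
\dim_{\F_p}H^1(\mathcal N)^{\mathcal G}\le(R+a)-(R-u)+(a+u)=2(a+u).
\]
So $\mathcal N$ is generated, as a closed normal subgroup of the pro-$p$ group $\mathcal G$, by $2(a+u)$ elements. Let $r_1',\dots,r_b'\in\Phi'$ consist of lifts of these elements and of lifts of Frobenius elements in $G_S$, one for each prime in $T$.

Let $\pi:\Phi'\to\Phi_{R,p}$ send $x_i$ to $x_i$ and every $z_j$ to $1$, and put $r_k=\pi(r_k')$ and $y_i=\pi(y_i')$. If $f$ satisfies \eqref{rel}, then $f\circ\pi$ factors through $\mathcal G$ and is trivial on $\mathcal N$. Hence it factors through $G_S$, and the resulting homomorphism kills the Frobenius elements at $T$. The composite $\varphi:G_F\to G_S\to P$ satisfies \eqref{values}. This proves Proposition I.

\section{Application of Ramsey's theorem}
Two sequences of integers $(i_1,\dots,i_t)$ and $(i_1',\dots,i_t')$ have the same \emph{order type} if, for all $\alpha$ and $\beta$, we have $i_\alpha<i_\beta$ exactly when $i'_\alpha<i'_\beta$. Repeated entries are allowed.

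\begin{lem}\label{lem1}
For positive integers $n,c,h$ there is an integer $R$ with the following property. Let $\kappa$ be any map from the non-empty sequences of length at most $c$ in $\{1,\dots,R\}$ to a set with $h$ elements. Then there is a subset $B\subseteq\{1,\dots,R\}$ with $n$ elements such that, on sequences with entries in $B$, the value of $\kappa$ depends only on the order type.
\end{lem}

\noindent{\bf Proof.}\ \
For $1\le s\le c$, colour a subset $\{i_1<\dots<i_s\}$ by the family of values $\kappa(i_{\nu(1)},\dots,i_{\nu(t)})$, where $t\le c$ and $\nu$ runs over the surjections $\{1,\dots,t\}\to\{1,\dots,s\}$. The number of colours is bounded in terms of $c$ and $h$. We apply Ramsey's theorem \cite{Ra} successively for $s=1,\dots,c$. If $R$ is large enough, we obtain a set $B$ with $n$ elements in which, for each $s\le c$, all subsets with $s$ elements have the same colour. A sequence is determined by its set of entries together with a surjection $\nu$, and $\nu$ depends only on its order type. So $B$ is as required.
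\hfill$\Box$

\medskip

Recall the Magnus isomorphism
\[
\F_p[[\Phi_{R,p}]]\simeq\F_p\langle\langle X_1,\dots,X_R\rangle\rangle,\qquad x_i\longmapsto1+X_i,
\]
onto the ring of non-commutative formal power series (\cite[Chapter 7]{Ko}). For $w\in\Phi_{R,W}$ and $p\mid\#W$, we write the image of the $p$-component of $w$ as
\[
\sum_I\mu_p(w;I)X_{i_1}\cdots X_{i_t}.
\]
Here $I=(i_1,\dots,i_t)$ runs over the finite sequences in $\{1,\dots,R\}$, and the empty sequence has coefficient $1$.

\begin{lem}\label{lem2}
Let $W$ be a finite nilpotent group, $n\ge1$ and $b\ge0$. There is an integer $R$ such that, for arbitrary $r_1,\dots,r_b,y_1,\dots,y_R\in\Phi_{R,W}$, some subset $B\subseteq\{1,\dots,R\}$ with $n$ elements has the following properties. For every $p\mid\#W$, and for sequences $I$ in $B$ of length less than $\#W$,
\begin{enumerate}
\item[(a)] $\mu_p(r_k;I)$ depends only on $p$, $k$ and the order type of $I$;
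\item[(b)] for $i\in B$, $\mu_p(y_i;I)$ depends only on $p$ and the order type of the sequence $(I,i)$ obtained by appending $i$ to $I$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.}\ \
Apply Lemma \ref{lem1} with $c=\#W$ to the map
\[
\kappa(i_1,\dots,i_t)=\Bigl(\bigl(\mu_p(r_k;i_1,\dots,i_t)\bigr)_{p,k},\ \bigl(\mu_p(y_{i_t};i_1,\dots,i_{t-1})\bigr)_p\Bigr).
\]
Its values lie in a set with $\prod_{p\mid\#W}p^{b+1}$ elements, a number which depends neither on $R$ nor on the $r_k$ and $y_i$.
\hfill$\Box$

\section{Final step of the construction}
We now prove Proposition II. Put $\ell=\#W$, and take $R$ and $B$ from Lemma \ref{lem2} with $n=d\ell$. We cut $B$ into consecutive blocks $B_1,\dots,B_d$ with $\ell$ elements each, so that every element of $B_j$ is smaller than every element of $B_{j+1}$. Let $f$ be defined by \eqref{f}. Let $f_j:\Phi_{R,W}\to W$ be the homomorphism which sends $x_i$ to $g_j$ for $i\in B_j$, and sends all the other $x_i$ to $1$. The image of $f_j$ is $\langle g_j\rangle$, so it is enough to prove the following lemma.

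\begin{lem}\label{lem3}
We have $f(r_k)=1$ for all $k$, and $f(y_i)=f_j(y_i)$ for all $j$ and all $i\in B_j$.
\end{lem}

\noindent{\bf Proof.}\ \
It suffices to check these equalities after projection to the Sylow $p$-subgroup $P$ of $W$, for each $p\mid\#W$. We denote this projection by a bar, and compute in the group ring $\F_p[P]$.

The augmentation ideal of $\F_p[P]$ is nilpotent of dimension $\#P-1$, so its $\#P$-th power is zero. Moreover $f(x_i)=1$ for $i\notin B$. Hence, for $w\in\Phi_{R,W}$,
\begin{equation}\label{exp}
\overline{f(w)}=\sum_I\mu_p(w;I)\,Z_I,\qquad
Z_I=(\overline{f(x_{i_1})}-1)\cdots(\overline{f(x_{i_t})}-1),
\end{equation}
where $I=(i_1,\dots,i_t)$ runs over the sequences in $B$ of length $t<\#P$. The element $Z_I$ depends only on the list of the blocks which contain $i_1,\dots,i_t$. Also, $\#P$ divides $\ell$, so that $(1+X)^\ell=(1+X^{\#P})^{\ell/\#P}$ in $\F_p[X]$. This shows that
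\begin{equation}\label{binom}
\binom{\ell}{s}\equiv0\pmod p\qquad(0<s<\#P).
\end{equation}

We begin with $w=r_k$. Call two sequences $I$ and $I'$ in $B$ \emph{equivalent} if they have the same order type and, in each position, their entries lie in the same block. By Lemma \ref{lem2}(a), equivalent sequences contribute the same term to \eqref{exp}. Suppose that $I$ has exactly $s_\alpha$ distinct entries in $B_\alpha$. A sequence equivalent to $I$ is obtained by choosing, for each $\alpha$, a subset of $B_\alpha$ with $s_\alpha$ elements, and substituting it in an order-preserving way for the entries of $I$ in $B_\alpha$. Every such choice preserves the order type, because the blocks are consecutive, and different choices give different sequences. Thus the class of $I$ has exactly
\[
\prod_{\alpha=1}^d\binom{\ell}{s_\alpha}
\]
elements. Since $s_\alpha<\#P$, this number is divisible by $p$ unless $I$ is empty, by \eqref{binom}. Only the constant term of \eqref{exp} remains, and $\overline{f(r_k)}=1$.

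Now let $w=y_i$ with $i\in B_j$. We use a finer relation: $I$ and $I'$ are related if they are equivalent and, in addition, agree in every position where the entry lies in $B_j$. The position of $i$ relative to an element of another block depends only on that block. Hence, if $I$ and $I'$ are related, the sequences $(I,i)$ and $(I',i)$ have the same order type. By Lemma \ref{lem2}(b), $I$ and $I'$ then contribute the same term to \eqref{exp}. The number of sequences related to $I$ is
\[
\prod_{\alpha\ne j}\binom{\ell}{s_\alpha},
\]
which is divisible by $p$ unless all the entries of $I$ lie in $B_j$. Therefore the sum \eqref{exp} may be restricted to sequences in $B_j$. The restricted sum is precisely the expansion of $\overline{f_j(y_i)}$, which proves the lemma.
\hfill$\Box$

\medskip

This establishes Proposition II, and with it Theorems \ref{thm1} and \ref{thm2}.

\end{document}
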